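# Skein modules of torus bundles for $\mathrm{SL}_N$ and $\mathrm{PGL}_N$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the generic dimensions of the $\mathrm{SL}_N$ and $\mathrm{PGL}_N$ skein modules of every oriented torus bundle over the circle, for every $N$. The two dimensions agree, as Langlands duality predicts. We obtain them by determining the $\mathrm{SL}_N$ skein category of the torus together with the action of Dehn twists. This also proves a conjecture of Gunningham, Jordan and Vazirani.

## 1. Results

Let $N\ge2$, let $K$ be an algebraic closure of $\mathbb C(v)$, and put $q=v^N$. Skein theory is taken over $K$, for the ribbon category $\mathrm{Rep}_q(\mathrm{SL}_N)$ or its full subcategory $\mathrm{Rep}_q(\mathrm{PGL}_N)$. Representations are graded by $\mathbb Z/N$, with the defining representation $V$ in degree $1$. Let $M_\gamma$ be the mapping torus of $\gamma\in \mathrm{SL}_2(\mathbb Z)$.

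### Previous results

* Kinnear [Ki] computed $\dim \mathrm{Sk}_{\mathrm{SL}_2}(M_\gamma)$ and posed the problem for higher $N$. The $\mathrm{SL}_N$ module has $N$ summands, of which only one, the empty-skein summand, is controlled by the skein algebra.
* Gunningham, Jordan and Vazirani [GJV] computed $\dim\mathrm{Sk}_{\mathrm{SL}_N}(T^3)$. They conjectured the decomposition (1) below.
* Bierent, Jordan, Vancraeynest and Vazirani [BJVV] computed $\dim\mathrm{Sk}_{\mathrm{GL}_N}(M_\gamma)$.
* Kaya [Ka] computed the empty-skein summand for $\mathrm{SL}_N$ and hyperbolic $\gamma$.

To my knowledge, the full $\mathrm{SL}_N$ dimension was unknown for $N\geq3$ and $\gamma\ne1$.

### New results

Put $\omega((a,b),(a',b'))=ba'-ab'$. For $x\in(\mathbb Z^2)^g$ write $|x|=\sum x_i$, and for $\xi\in\mathbb Z^2$ write $\iota(\xi)=(\xi,\dots,\xi)$. Define
$$L_{g,d}=(\mathbb Z^2)^g/\iota(d\mathbb Z^2),\qquad \omega_g(x,y)=g\sum_i\omega(x_i,y_i)-\omega(|x|,|y|).$$
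The groups $S_g$ and $\mathrm{SL}_2(\mathbb Z)$ act on $L_{g,d}$. Let
$$o_{g,d}(\gamma)=\sum_{[w]}\#\big\{C(w)\text{-orbits on }\operatorname{Tors}\big(L_{g,d}/(1-w\gamma)L_{g,d}\big)\big\},$$
where $[w]$ runs over the conjugacy classes of $S_g$ and $C(w)$ is the centralizer. Let $\phi$ be Euler's function.

**Theorem 1.** For all $N\ge 2$ and all $\gamma\in\mathrm{SL}_2(\mathbb Z)$,
$$\dim\mathrm{Sk}_{\mathrm{SL}_N}(M_\gamma)=\dim\mathrm{Sk}_{\mathrm{PGL}_N}(M_\gamma)=\sum_{gd=N}\phi(d)\,o_{g,d}(\gamma).$$

The first equality is the Langlands duality conjecture of Ben-Zvi, Gunningham, Jordan and Safronov [J] for these groups and manifolds. For $N=2$ the formula is Kinnear's. For $\gamma=1$ it gives the value $\sum_{\mu\vdash N}\gcd(\mu)^3$ of [GJV].

**Corollary 2.** Suppose $|\operatorname{tr}\gamma|>2$. Let $U_0=0$, $U_1=1$ and $U_{j+1}=|\operatorname{tr}\gamma|\,U_j-U_{j-1}$. Then
$$\dim\mathrm{Sk}_{\mathrm{SL}_N}(M_\gamma)=\sum_{\mu\vdash N}\big|H_1(M_\gamma;\mathbb Z/\gcd\mu)\big|\;|\operatorname{tr}\gamma-2|^{k-1}\,U_{j_1}\cdots U_{j_k},$$
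where $j_1,\dots,j_k$ are the multiplicities of the distinct parts of $\mu$.

For $\gamma=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ and $N=2,3,4,5$, the dimensions are $5,12,35,76$.

Let $Q_{g,d}(v)$ be the algebra with basis $m_x$, $x\in L_{g,d}$, and product $m_xm_y=v^{\omega_g(x,y)}m_{x+y}$.

**Theorem 3.** Put $g=\gcd(n,N)$ and $d=N/g$. The full subcategory of $\mathrm{SkCat}_{\mathrm{SL}_N}(T^2)$ on objects of total degree $n$ is Morita equivalent to $Q_{g,d}(v)\rtimes S_g$, with the standard Dehn twists acting through their action on $L_{g,d}$. In particular,
$$\mathrm{SkCat}_{\mathrm{SL}_N}(T^2)\text{-mod}\simeq\bigoplus_{d\mid N}\big(\mathrm{SkAlg}_{\mathrm{SL}_{N/d}}(T^2)\text{-mod}\big)^{\oplus d^2\phi(d)},\tag{1}$$
where the $\mathrm{SL}_{N/d}$ skein algebra has quantum parameter $q^{1/d}=v^{N/d}$.

### Method and conventions

We identify relative skein algebras with simple quotients of double affine Hecke algebras, and reduce those by a Euclidean algorithm. Its two moves are analogues of the shift functors [BEG] and the rank symmetry [EGL] for rational Cherednik algebras. The quotients are defined by a form of the wheel condition of [FJMM].

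We write $a\doteq b$ for equality up to a nonzero scalar. A *marked algebra* is an algebra graded by $\mathbb Z^2$ or $(\mathbb Z/N)^2$, with automorphisms $\tau_\pm$ acting on degrees by
$$\tau_+(a,b)=(a+b,b),\qquad \tau_-(a,b)=(a,a+b).$$
The *grading automorphism* $\kappa_{\alpha,\beta}$ multiplies degree $(a,b)$ by $\alpha^a\beta^b$.

We write $B\sim B'$ for the equivalence relation generated by marked isomorphisms and by $B\sim\epsilon B\epsilon$. Here $\epsilon$ is a $\tau_\pm$-fixed idempotent of degree zero which is *full*: $B\epsilon B=B$. This relation preserves the graded centre. It also preserves
$$HH_0(B,\theta)=B/\operatorname{span}\{ab-\theta(b)a\}$$
when $\theta$ is a word in $\tau_\pm^{\pm1}$ or a grading automorphism.

## 2. A simple quotient of the double affine Hecke algebra

In §§2–3, $n$ and $N$ are arbitrary positive integers. The parameters $p,t=s^2\in K^\times$ are not roots of unity and satisfy $t^n=p^N$.

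Let $n_0$ be the order of $t$ in $K^\times/p^{\mathbb Z}$. Put $g=n/n_0$ and $\Pi=p^{\mathbb Z}t^{\mathbb Z}$. Fix a homomorphism $h:K^\times\to\mathbb R$, called *height*, with $h(p)=1$. Then $h(t)>0$.

### 2.1 Standard facts

See [C, Mac] for this subsection. The algebra $H=H_n(p,t)$ is generated by $R=K[X_1^{\pm1},\dots,X_n^{\pm1}]$, elements $T_1,\dots,T_{n-1}$, and $\pi^{\pm1}$. Put $X_{i+n}=pX_i$. The relations are the braid relations and
$$(T_i-s)(T_i+s^{-1})=0,\qquad T_iX_iT_i=X_{i+1},\qquad [T_i,X_j]=0\quad(j\not\equiv i,i+1),$$
$$\pi X_i=X_{i+1}\pi,\qquad \pi T_i=T_{i+1}\pi\quad(i\le n-2),\qquad[\pi^n,T_i]=0.$$

Let $\widehat W$ be the group of bijections of $\mathbb Z$ with $w(i+n)=w(i)+n$. It acts on $R$ by $wX_i=X_{w(i)}$. The algebra $H$ embeds in $\operatorname{Frac}(R)\rtimes\widehat W$, with $\pi(i)=i+1$ and
$$T_i=s+\frac{sX_i-s^{-1}X_{i+1}}{X_i-X_{i+1}}(s_i-1).\tag{2}$$
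The elements $T_w$, $w\in\widehat W$, form an $R$-basis on either side. They are Bruhat-triangular with respect to the elements $w$.

Products of $\pi^{\pm1}$ and the intertwiners $(tX_i-X_{i+1})s_i$ along reduced words give elements $\Phi_w\in H\cap Rw$ with
$$\Phi_{w^{-1}}f\,\Phi_w\doteq w^{-1}(f)\,\delta_w,\qquad \delta_w=\prod(tX_i-X_j)(tX_j-X_i).\tag{3}$$
The product runs over the pairs $i<j$ with $w(i)>w(j)$, modulo simultaneous translation by $n$.

Put $Y_1=\pi T_{n-1}\cdots T_1$ and $Y_{i+1}=T_i^{-1}Y_iT_i^{-1}$. There is an anti-involution $\vartheta$ fixing the $T_i$ and exchanging $X_i$ with $Y_i^{-1}$. Grade $H$ by $\deg T_i=0$, $\deg X_i=(1,0)$ and $\deg\pi=(0,1)$. Let $\tau_+$ fix $R$ and the $T_i$ and send $\pi$ to $X_1\pi$. Then $\tau_-=\vartheta\tau_+\vartheta$ fixes $\pi$ and the $T_i$ and sends $X_1$ to $Y_1X_1$.

### 2.2 Supports of ideals

View a point $x\in(K^\times)^n$ as a word, extended to all integer indices by $x_{i+n}=px_i$. Thus $(wx)_{w(i)}=x_i$. Call $x$ *regular* if all $x_i$, $i\in\mathbb Z$, are distinct. Call it *admissible* if it is regular and for each $i$ there is $j>i$ with $x_j=tx_i$. A concatenation of $g$ general strings $(a,ta,\dots,t^{n_0-1}a)$ is admissible.

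Let $R_x$ be the local ring at $x$. For a proper two-sided ideal $I$, put $\mathfrak a=I\cap R$, and let $Z(I)$ be its zero set. A *weight module* is a direct sum of finite-dimensional generalized $R$-eigenspaces.

**Lemma 4.**

(a) If $wx\notin Z(I)$, then $\delta_w\in\mathfrak aR_x$.

(b) If $x_i=x_{i+1}$, then $\mathfrak aR_x$ is stable under $\partial_i=(X_i-X_{i+1})^{-1}(1-s_i)$.

(c) $H/I$ has a nonzero weight module whose weights lie in one $\widehat W$-orbit.

*Proof.* Part (a) follows from (3).

For (b), let $f\in\mathfrak a$ and $f'=\delta_{s_i}f$. Both $f'$ and $s_if'$ lie in $\mathfrak a$. Hence so does
$$T_if'-s_i(f')T_i\doteq X_{i+1}\delta_{s_i}\partial_if.$$
The factor $X_{i+1}\delta_{s_i}$ is a unit at $x$, and denominators in $R_x$ can be chosen $s_i$-invariant.

For (c), take $x\in Z(I)$. The module $H\otimes_R\widehat R_x$ is a union of finite free $\widehat R_x$-modules. On these, $R$ acts triangularly from the left, with diagonal characters reducing to the points $wx$. By Hensel's lemma the module splits into components indexed by $\widehat Wx$. Each has finite rank, because stabilizers in $\widehat W$ are finite. The nonzero quotient $(H/I)\otimes_R\widehat R_x$ inherits this splitting. By Nakayama's lemma, the weight module $H/(I+H\mathfrak m_x)$ is nonzero. ∎

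Write $P_k=\sum_{i=1}^n X_i^k$ and define
$$\mathcal Y(z)=\exp\Big(-\sum_{k\ge1}\frac{1-t^k}{1-p^k}P_k\frac{z^k}{k}\Big),\qquad\text{so that}\qquad\frac{\mathcal Y(pz)}{\mathcal Y(z)}=\prod_{i=1}^n\frac{1-tX_iz}{1-X_iz}.\tag{4}$$
Let $J\subset R$ be generated by the coefficients of $z^k$ for $k>N$, and put
$$\overline H=\overline H(n,N;p,t)=H/HJH.$$

**Lemma 5.**

(a) At a zero $x$ of $J$, the multiset of classes of $x_1,\dots,x_n$ modulo $p^{\mathbb Z}$ is $t$-invariant.

(b) If $J\subset I$, every regular point of $Z(I)$ is admissible.

(c) Admissible points are zeros of $J$. At such a point, $\operatorname{Spec}R/J$ has tangent space of dimension at most $g$.

(d) Formula (2) makes the space $\mathbb F$ of all functions on admissible points an $\overline H$-module.

*Proof.* At a zero of $J$ we have $\mathcal Y=\prod(1-y_kz)$. So (4) gives an equality of divisors $\mathbf x-t\mathbf x=\mathbf y-p\mathbf y$ with $\mathbf y$ effective. This proves (a).

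If $x$ is also regular and $tx_1=p^mx_j$ with $1\le j\le n$, effectivity forces $m\ge0$. This is the admissibility condition for $i=1$. Since $Z(I)$ is $\pi$-stable, (b) follows.

At an admissible point, $tx_i=p^{m_i}x_{\sigma(i)}$ with $\sigma\in S_n$, $m_i\ge0$ and $\sum m_i=N$. Therefore $\mathcal Y=\prod_i\prod_{0\le l<m_i}(1-p^lx_{\sigma(i)}z)$ has degree $N$. For a tangent vector $\dot x_i=\eta_ix_i$, the series $f=\dot{\mathcal Y}/\mathcal Y$ is a rational function, and
$$f(pz)-f(z)=\sum_i\eta_i\Big(\frac{x_iz}{1-x_iz}-\frac{tx_iz}{1-tx_iz}\Big).$$
After multiplication by $dz/z$, the residues of the left side sum to zero over each $p^{\mathbb Z}$-orbit. Hence $\eta_i=\eta_{\sigma(i)}$. As $\sigma$ has $g$ cycles, (c) follows.

Finally, $H$ acts on functions on regular points. If $x$ is admissible, so are $\pi^{\pm1}x$. So is $s_ix$, unless $x_{i+1}=tx_i$, and then the coefficient of $s_i$ in (2) vanishes. This proves (d). ∎

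**Proposition 6.** If $I$ is a proper ideal containing $J$, then $Z(I)$ contains every admissible point.

*Proof. Step 1: characters.* Let $\chi(y)=\dim M_y$ be the character of a module from Lemma 4(c), supported on an orbit $\mathcal O$.

Characters of finite-dimensional affine Hecke algebra modules satisfy the Serre relations [Gr]. That is, they define functionals on the enveloping algebra $U(\mathfrak n)$ with generators indexed by $K^\times$ and Dynkin edges $\{a,ta\}$. This applies to $\chi$ on each $S_n$-orbit. Invertibility of $\pi$ also gives
$$\chi(y_1,\dots,y_n)=\chi(y_2,\dots,y_n,py_1).\tag{5}$$
Let $\mathcal T$ be the space of functionals on $U(\mathfrak n)$ that are supported on $\mathcal O$ and satisfy (5).

Root vectors of $\mathfrak n$ are indexed by *segments* $(a,t^{-1}a,\dots,t^{1-l}a)$. Consider multisets of segments whose concatenation lies in $\mathcal O$, each segment being taken up to scaling by $p^{\mathbb Z}$. They form a finite set $\mathcal M$. Modulo lower PBW degree, a product of root vectors can be reordered, and (5) lets us scale its first factor by $p$. Induction on PBW degree gives $\dim\mathcal T\le|\mathcal M|$.

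For $\mathbf m\in\mathcal M$, choose a concatenation $x_{\mathbf m}$ of its segments. The subalgebra generated by $R$ and the $T_i$ inside the segments has the character $X\mapsto x_{\mathbf m}$, $T_i\mapsto-s^{-1}$. The induced $H$-module has character $\chi_{\mathbf m}\in\mathcal T$, where
$$\chi_{\mathbf m}(y)=\#\{w\in\widehat W:\ wx_{\mathbf m}=y,\ w\text{ is increasing on each segment}\}.$$

For $\mathbf m'\in\mathcal M$, form a block $b_r$ from the $r$-th letters of its segments. Scale each letter by a power of $p$ to have height in $[0,1)$, and sort the block by height, keeping equal letters adjacent. Put
$$y_{\mathbf m'}=(p^{k_1}b_1,p^{k_2}b_2,\dots),\qquad k_1\gg k_2\gg\cdots.$$
In the extended word, a letter $a$ from block $r$ has position $n(h(a)-k_r)+O(1)$, and each extended block is sorted by height. So when $y_j=t^{-1}y_i$, we have $j>i$ exactly when $j$ belongs to a later block than $i$.

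Thus $\chi_{\mathbf m}(y_{\mathbf m'})$ counts the bijections of letters that preserve classes modulo $p^{\mathbb Z}$ and strictly increase the block number along each segment of $\mathbf m$.

Let $\nu(\mathbf m)$ be the sum of the positions of all letters within their segments. Such a bijection forces $\nu(\mathbf m)\le\nu(\mathbf m')$. In case of equality, the $r$-th letters agree for every $r$, so $\mathbf m=\mathbf m'$. Also $\chi_{\mathbf m}(y_{\mathbf m})>0$. The matrix $(\chi_{\mathbf m}(y_{\mathbf m'}))$ is therefore invertible, and it is independent of the $k_r$.

It follows that the $\chi_{\mathbf m}$ form a basis of $\mathcal T$. Hence, for some $\mathbf m'$, we have $\chi(y_{\mathbf m'})\ne0$ for all sufficiently separated $k_r$. By Zariski density, $Z(I)$ contains $x=(c_1b_1,c_2b_2,\dots)$ for all $c_r\in K^\times$. Choose the $c_r$ so that different blocks meet different $\Pi$-cosets. Then:

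* $x_j=tx_i$ implies $j>i$;
* letters among $x_1,\dots,x_n$ that agree modulo $p^{\mathbb Z}$ are equal and consecutive.

*Step 2: separating equal letters.* By Lemma 5(a), the letters of $x$ in one $\Pi$-coset form $n_0$ runs of a common length $k$. Label them $(a,j)$, with $a\in\mathbb Z/n_0$ and $1\le j\le k$, so that multiplication by $t$ takes the class of run $a$ to that of run $a+1$. Call the letters with fixed $j$ a *wheel*. There are $g$ wheels in total.

Multiply the wheels by widely separated powers of $p$, with exponents increasing in $j$. The result has the form $wx$. Put $z_{a,j}=X_{(a,j)}/x_{(a,j)}$. Up to a unit of $R_x$, the element $\delta_w$ is the product over the cosets of
$$\prod_a\prod_{j<j'}(z_{a,j}-z_{a+1,j'}).$$
Apply the longest divided difference operator of every run. We obtain
$$\sum_{(\sigma_a)\in S_k^{n_0}}\ \prod_a\prod_{j<j'}\frac{z_{a,\sigma_aj}-z_{a+1,\sigma_{a+1}j'}}{z_{a,\sigma_aj}-z_{a,\sigma_aj'}}.$$
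This is a polynomial of degree zero. Evaluate it at $z_{a,j}=z_j$, with the $z_j$ distinct. Only the terms with all $\sigma_a$ equal survive, so the value is $k!$.

If $wx\notin Z(I)$, Lemma 4(a,b) would therefore give $1\in\mathfrak aR_x$, a contradiction. So $wx\in Z(I)$. By density again, $Z(I)$ contains all points obtained by scaling the $g$ wheels independently.

*Step 3.* The regular points of this family are admissible, and they meet the orbit of every admissible point. If $y$ and $wy$ are both admissible, then $w$ reverses no pair with $y_j=ty_i$. So $\delta_w(y)\neq0$. Lemma 4(a) completes the proof. ∎

**Theorem 7.** The algebra $\overline H$ is simple, and $\tau_\pm$ descend to it.

*Proof.* First, $H$ is left Noetherian. In the associated graded algebra for the length filtration, $\bar T_wf=w(f)\bar T_w$. Also $\bar T_w\bar T_{w'}$ equals $\bar T_{ww'}$ if lengths add, and is zero otherwise. Consider the subalgebra generated by $R$, $\pi^{-n}$, and the commuting elements $\bar T_\mu$ for translations $\mu\in\{0,1\}^n$. It is a quotient of an iterated skew polynomial ring, so it is Noetherian. If the sorted translation part of $w$ has a gap of at least $2$, a nonconstant $\mu$ splits off on the left with lengths adding. Hence $\operatorname{gr}H$ is a finite module over this subalgebra.

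By Lemma 5(d), $I_0=HJH$ is proper. Let $I\supset I_0$ be proper, and let $x$ be admissible. By Proposition 6, $Z(I)$ contains the $g$-dimensional torus obtained by scaling the wheels of $x$. By Lemma 5(c), $R_x/JR_x$ is then regular of dimension $g$, and $\mathfrak aR_x=JR_x$.

Since $x$ is regular, $H\otimes_RR_x=\bigoplus_w\Phi_wR_x$. The points $wx$ are distinct, so the Chinese remainder theorem for the left $R$-action gives
$$I\otimes_RR_x=\bigoplus_w\Phi_w\mathfrak a_w,\qquad \mathfrak a_1=JR_x.$$
If $wx$ is not admissible, then $\mathfrak a_w=R_x$ by Lemma 5(b). Otherwise $\delta_w$ is a unit at $x$, so $\mathfrak a_w=\mathfrak a_1$. Thus $I\otimes R_x=I_0\otimes R_x$.

As $I$ is finitely generated as a left ideal, $If\subset I_0$ for some $f\in R$ with $f(x)\ne0$. The two-sided ideal $\{b:Ib\subset I_0\}$ contains $J$ and $f$. By Proposition 6 it equals $H$. Hence $I=I_0$.

Finally, $\tau_+$ preserves every maximal ideal. Such an ideal is the annihilator of a weight module, by Lemma 4(c). Choose invertible formal germs $G$ at all points of $K^\times$ with $G(z)=zG(pz)$; this is possible because $p^{\mathbb Z}$ acts freely. On the module, conjugation by $\prod_i G(X_i)$ implements $\tau_+$. It follows that $\tau_-=\vartheta\tau_+\vartheta$ also preserves every maximal ideal. ∎

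## 3. The Euclidean algorithm

Let $e$ and $e_-$ be the symmetrizer and antisymmetrizer of the finite Hecke algebra. Put $\Gamma=R^{S_n}$ and $\Delta_t=\prod_{i<j}(tX_i-X_j)$. By [Mac, §5.5],
$$e\doteq\sum_{u\in S_n}u\circ\prod_{i<j}\frac{X_i-tX_j}{X_i-X_j},\qquad e_-\doteq\frac{\Delta_t}{\Delta_1}\sum_{u\in S_n}\operatorname{sgn}(u)\,u.$$
Let $D_i$ be the shift $X_i\mapsto pX_i$, and put $D_I=\prod_{i\in I}D_i$. Define the Macdonald operators
$$\mathcal E_k^t=\sum_{|I|=k}\prod_{i\in I,\,j\notin I}\frac{X_i-tX_j}{X_i-X_j}D_I,\qquad\mathcal E_{-k}^t=\sum_{|I|=k}\prod_{i\in I,\,j\notin I}\frac{tX_i-X_j}{X_i-X_j}D_I^{-1}.$$

On symmetric functions, $\pi^k=D_{\{1,\dots,k\}}$ and $\pi^{-k}=D^{-1}_{\{n-k+1,\dots,n\}}$. Sum first over the two blocks of indices, using $\sum_u\operatorname{sgn}(u)\,u(\Delta_t)\doteq\Delta_1$ in each block. On symmetric functions this gives
$$e\pi^{\pm k}e\doteq\mathcal E^t_{\pm k},\qquad\Delta_t^{-1}e_-\pi^{\pm k}\Delta_t\doteq\mathcal E_{\pm k}^{t/p}.\tag{6}$$
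Since $\tau_+(\pi^k)=X_1\cdots X_k\pi^k$, replacing $\pi^{\pm k}$ by $\tau_+(\pi^{\pm k})$ inserts the factor $\prod_{i\in I}X_i^{\pm1}$ in these sums.

We have $Y_1\cdots Y_k=\pi^kT_u$, where $u$ is the shortest permutation taking the first $k$ indices to the last $k$. Applying $\tau_+$ and $\vartheta$ gives $\tau_-(X_1\cdots X_k)=Y_1\cdots Y_kX_1\cdots X_k$. Repeated use of $T_iX_i=X_{i+1}T_i^{-1}$ then gives
$$\tau_-(X_1\cdots X_k)\doteq\tau_+(\pi^k)\cdot(\text{a product of }T_i^{-1}).\tag{7}$$

Call nonzero generators $\mathsf x_\pm,\mathsf y_\pm$ of a marked algebra, of degrees $(\pm r,0)$ and $(0,\pm r)$, *standard* if $\tau_+$ fixes $\mathsf x_\pm$, $\tau_-$ fixes $\mathsf y_\pm$, and
$$\tau_+\mathsf y_\pm\doteq\tau_-\mathsf x_\pm\doteq[\mathsf x_\pm,\mathsf y_\pm],\qquad[[\mathsf x_+,\mathsf y_+],\mathsf y_-]\doteq\mathsf x_+,\qquad[[\mathsf y_+,\mathsf x_-],\mathsf x_+]\doteq\mathsf y_+.$$

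**Lemma 8.** Suppose an isomorphism of $\mathbb Z^2$-graded algebras matches standard generators up to scalars. Then its composite with some grading automorphism is a marked isomorphism.

*Proof.* Transport the second marking $\tau'_\pm$ to the first algebra. Then $\tau_+^{-1}\tau'_+$ fixes $\mathsf x_\pm$ and scales $\mathsf y_\pm$. The two scalars are inverse, by the first double commutator relation. So $\tau'_+=\tau_+\kappa_{1,\alpha}$, and similarly $\tau'_-=\tau_-\kappa_{\beta,1}$. Conjugation by $\kappa_{\alpha,\beta}$ takes $\tau_\pm$ to $\tau'_\pm$. ∎

The next lemma is familiar for independent parameters (compare [SV]), but we need it at special ones. Part (a) uses the leading-term argument of [BFN].

**Lemma 9.**

(a) $eHe$ is generated by $\Gamma e$ and the elements $e\pi^{\pm k}e$, $1\le k\le n$.

(b) If $pt$ is not a root of unity, then $\mathsf x_\pm=P_{\pm1}e$ and $\mathsf y_\pm=e\pi^{\pm1}e$ are standard generators of $eHe$ and of its nonzero marked quotients.

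Both statements hold for $e_-$, with $p/t$ in place of $pt$.

*Proof.* We will not use $t^n=p^N$. So the last assertion follows on replacing $s$ by $-s^{-1}$ in the presentation.

(a) For dominant $\lambda\in\mathbb Z^n$, let $W_\lambda\subset S_n$ be its stabilizer, and let $w_\lambda$ be the shortest element of $S_nD^\lambda S_n$. Then $w_\lambda\in D^\lambda S_n$, and $T_iT_{w_\lambda}e=sT_{w_\lambda}e$ for $s_i\in W_\lambda$.

The elements $efT_{w_\lambda}e$, $f\in R$, span $eHe$. Inserting the symmetrizer of $W_\lambda$ on both sides of $f$, we may take $f\in R^{W_\lambda}$. On symmetric functions, where $eHe$ acts faithfully, this element is $fc_\lambda D^\lambda$ plus terms lower in dominance order. Here $c_\lambda\ne0$ is independent of $f$.

Write $\lambda$ as a sum of vectors $(1^k,0^{n-k})$ and $(-1,\dots,-1)$. The corresponding product of the operators $e\pi^ke$ and $\pi^{-n}e$ lies in the $K$-span of the $eT_{w_\mu}e$. By (6), its top term is therefore $\doteq c_\lambda D^\lambda$.

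Inserting $P_j$ between factors, or at either end, multiplies the top term by $D^\mu(P_j)$, where $\mu$ is a partial sum. Since $p^j\ne1$, these functions span the $j$-th power sums of the separate blocks of $W_\lambda$. Those power sums generate $R^{W_\lambda}$. Induction on $\lambda$ proves (a).

(b) Let $\mathcal E^{(a)}$ be $\mathcal E_1^t$ with its $i$-th term multiplied on the left by $X_i^a$. Then $[P_{\pm1},\mathcal E^{(a)}]=(1-p^{\pm1})\mathcal E^{(a\pm1)}$. In $[\mathcal E^{(a)},\mathcal E^t_{-1}]$ the terms $D_iD_j^{-1}$ with $i\neq j$ cancel. The remaining terms give
$$[\mathcal E^{(a)},\mathcal E^t_{-1}]=\frac{1-p}{(1-t)(1-pt)}\sum_{u\ne0,\infty}\operatorname{Res}\ u^a\prod_j\frac{(u-tX_j)(ptu-X_j)}{(u-X_j)(pu-X_j)}\frac{du}u.$$

Expand at $\infty$ for $a>0$ and at $0$ for $a<0$. The result is a nonzero multiple of $(1-t^a)(1-(pt)^{-a})P_a$, plus a polynomial in the $P_b$ with $0<b/a<1$. So the four elements generate a subalgebra containing $\Gamma e$.

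This subalgebra is $\vartheta$-stable, since $\vartheta\mathsf x_\pm\doteq\mathsf y_\mp$. It therefore contains $e(Y_1\cdots Y_k)^{\pm1}e\doteq e\pi^{\pm k}e$, and (a) applies. The standard relations follow from (7), the cases $a=\pm1$, and $\vartheta$.

In a marked quotient, $\mathsf x_+$ vanishes if and only if $\mathsf y_+$ does, and likewise for the minus sign. Neither pair can vanish in a nonzero quotient, because $X_1\cdots X_ne$ is a unit. ∎

Let $A_{g,r}$ have basis $m_x$, $x\in(\mathbb Z^2)^g$, with
$$m_xm_y=v^{r^2g\sum_i\omega(x_i,y_i)}m_{x+y},\qquad\deg m_x=r|x|,\qquad\tau_\pm m_x=m_{\tau_\pm x}.$$

**Proposition 10.** Suppose $p/v^{2n}$ and $t/v^{2N}$ are roots of unity.

(a) $\overline H(n,N;p,t)\sim\overline H(N,n;t,p)$.

(b) If $N>n$, then $\overline H(n,N;p,t)\sim\overline H(n,N-n;p,t/p)$.

(c) If $N=n$ and $\{p,t\}=\{v^{2n},\zeta v^{2n}\}$ with $\zeta$ of order $r$, then $g=n/r$ and $\overline H\sim A_{g,r}\rtimes S_g$.

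*Proof.* Let $\mathbb N$ include $0$. Let $\Omega(n;p,t)$ be the set of $n$-element subsets $\mathbf x\subset K^\times$ that inject into $K^\times/p^{\mathbb Z}$ and satisfy $t\mathbf x\subset p^{\mathbb N}\mathbf x$. These are exactly the underlying sets of admissible points, as one sees by sorting by height.

Thus $e\mathbb F$ is the space of functions on $\Omega(n;p,t)$. At an admissible point, $\Delta_t\ne0$ exactly when $\mathbf x\in\Omega(n;p,t/p)$. So multiplication by $\Delta_t$ identifies the functions on $\Omega(n;p,t/p)$ with $e_-\mathbb F$. This space is nonzero when $N\ge n$.

By Theorem 7, these nonzero idempotents are full, and their corner algebras act faithfully on these spaces. The actions are given by (6). Part (b) now follows from Lemmas 8 and 9.

For (a), put $S=p^{\mathbb N}\mathbf x$. This set is stable under $p$ and $t$ and is bounded below in height. It meets $g$ cosets of $\Pi$ and contains all their elements of large height. These cosets consist of $N$ cosets of $t^{\mathbb Z}$ in total. Hence
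$$\mathbf x=S\setminus pS\quad\longleftrightarrow\quad\mathbf y=S\setminus tS$$
is a bijection $\Omega(n;p,t)\cong\Omega(N;t,p)$. It satisfies $\mathbf x-t\mathbf x=\mathbf y-p\mathbf y$ as divisors. So $(1-t^k)P_k(\mathbf x)=(1-p^k)P_k(\mathbf y)$, and
$$\psi(u):=\prod_i\frac{u-tx_i}{u-x_i}=\prod_j\frac{u-py_j}{u-y_j}.$$
Moreover,
$$(1-t)(\mathcal E^t_1f)(S)=\sum_{a\text{ a pole of }\psi}\operatorname{Res}_a\Big(\psi\,\frac{du}u\Big)f(S\setminus\{a\}),$$
$$(t-1)t^{-n}(\mathcal E^t_{-1}f)(S)=\sum_{a\text{ a zero of }\psi}\operatorname{Res}_a\Big(\psi^{-1}\frac{du}u\Big)f(S\cup\{a/(pt)\}).$$
The right sides are symmetric in $p$ and $t$. The standard generators on the two sides therefore agree up to scalars, and Lemma 8 proves (a).

For (c), a point of $\Omega(n;p,t/p)$ is a union of $g$ cosets of the $r$-th roots of unity. Let $z_1,\dots,z_g$ be their $r$-th powers, and let $\mathsf D_j$ send $z_j$ to $p^rz_j=v^{2r^2g}z_j$. The $z_j^{\pm1}$ and $\mathsf D_j^{\pm1}$ generate $A=A_{g,r}$.

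In $\mathcal E^{t/p}_{\pm k}$, the coefficient indexed by $I$ is constant and nonzero if $I$ is a union of these cosets, and is zero otherwise. By Lemma 9(a), $e_-\overline He_-$ is thus generated by the symmetric Laurent polynomials in $z$ and those in $\mathsf D$.

The algebra $A^{S_g}$ is generated by the elements $\Sigma_\xi=\sum_jm_{(0,\dots,\xi,\dots,0)}$, with $\xi$ in position $j$. They satisfy $[\Sigma_\xi,\Sigma_\eta]\doteq\Sigma_{\xi+\eta}$ when $\omega(\xi,\eta)\ne0$. So $\sum z_j^{\pm1}$ and $\sum\mathsf D_j^{\pm1}$ are standard generators, and $e_-\overline He_-=A^{S_g}$.

Up to scalars, these generators are $e_-(X_1\cdots X_r)^{\pm1}e_-$ and $e_-\pi^{\pm r}e_-$. By (7) and the remark after (6), they are also standard for the marking of $\overline H$. So Lemma 8 applies. Finally, $A$ is simple and $S_g$ acts by outer automorphisms. Hence $A\rtimes S_g$ is simple, and $A^{S_g}\sim A\rtimes S_g$. ∎

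## 4. Relative skein algebras

Fix $N$ again. For $\mathrm{PGL}_N$ we will need twisted skein categories, as in [J]. Fix a point $*\in T^2$ and $\zeta\in K$ with $\zeta^N=1$. Let $\mathcal C^\zeta$ be the $\mathrm{SL}_N$ skein category of $T^2\setminus\{*\}$, modulo the following relation: passing a strand of degree $j$ positively through the line $*\times[0,1]$ multiplies a skein by $\zeta^j$.

Thus $\mathcal C^1=\mathrm{SkCat}_{\mathrm{SL}_N}(T^2)$. Objects of different total degrees have no nonzero morphisms between them.

Let $E=E_n^\zeta$ be the endomorphism algebra of $n\geq1$ points coloured by $V$. Place them in a small disc, in order along a horizontal circle. Place $*$ off that circle, in the vertical annulus between point $n$ and point $1$. The algebra $E$ is graded by $H_1(T^2;\mathbb Z/N)$. It is marked by Dehn twists about a vertical and a horizontal curve that avoid the disc and $*$. Define
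$$\widehat E=\bigoplus_{\xi\in\mathbb Z^2}E_{\xi\bmod N}\otimes u^\xi,\qquad u^\xi u^\eta=v^{\omega(\xi,\eta)}u^{\xi+\eta},\qquad\tau_\pm u^\xi=u^{\tau_\pm\xi}.$$

**Proposition 11.** If $E\ne0$, then $\widehat E\cong\overline H(n,N;\zeta v^{2n},v^{2N})$ as marked algebras.

The braid model, and the idea of removing loops by moving them around the torus, come from Morton and Samuelson [MS].

*Proof. The homomorphism.* Use the translation-invariant framing. Let $\sigma_i$ be the elementary braids. Let $\varpi$ move each point one step along the horizontal circle. Let $\mathcal X_i$ move point $i$ around its vertical circle, in the direction for which $\sigma_i\mathcal X_i\sigma_i=\mathcal X_{i+1}$. Give $\mathcal X_i$ and $\varpi$ the degrees $(1,0)$ and $(0,1)$.

These braids generate the torus braid group. They satisfy the relations of §2.1 other than the quadratic one, with $\varpi\mathcal X_n\varpi^{-1}=\zeta\mathcal X_1$; this fixes our sign convention for passing $*$. The skein relation is
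$$v\sigma_i-v^{-1}\sigma_i^{-1}=s-s^{-1},\qquad s=v^N.\tag{8}$$
With $p=\zeta v^{2n}$ and $t=s^2$, we obtain a homomorphism $H\to\widehat E$ by
$$T_i\mapsto v\sigma_i,\qquad X_i\mapsto v^{2i}\mathcal X_iu^{(1,0)},\qquad\pi\mapsto\varpi u^{(0,1)}.$$

The vertical twist fixes $\sigma_i$ and $\mathcal X_i$, and sends $\varpi$ to a multiple of $\mathcal X_1\varpi$. The horizontal twist fixes $\sigma_i$ and $\varpi$, and sends $\mathcal X_1$ to a multiple of $\varpi\sigma_{n-1}\cdots\sigma_1\mathcal X_1$. They thus correspond to $\tau_+\kappa_{1,\alpha}$ and $\tau_-\kappa_{\beta,1}$. As in Lemma 8, a grading automorphism of $H$ removes these scalars.

*It kills $J$.* For $0\le i\le n$, let $\ell_i(W)$ be the vertical $W$-coloured loop between points $i$ and $i+1$. The loops $\ell_0$ and $\ell_n$ lie on opposite sides of $*$. Each $\ell_i$ is a homomorphism from the representation ring. Let $\Psi_k$ be the virtual representation whose character is the $k$-th power sum.

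Morton [Mo] proved that, in the HOMFLYPT skein of the annulus, the difference between the $k$-th power sum passing on the two sides of a transverse strand is $s^k-s^{-k}$ times that strand winding $k$ times. In the normalization (8), this reads
$$v^k\ell_i(\Psi_k)-v^{-k}\ell_{i-1}(\Psi_k)=(s^k-s^{-k})\mathcal X_i^k.$$
Multiply by $v^{(2i-1)k}$, sum over $i$, and use $\ell_n(\Psi_k)=\zeta^k\ell_0(\Psi_k)$. This gives
$$(p^k-1)\ell_0(\Psi_k)=(vs)^{-k}(t^k-1)\sum_i(v^{2i}\mathcal X_i)^k.$$
Hence $\mathcal Y(z)$ maps to $\sum_k\ell_0(\Lambda^kV)(-vsz\,u^{(1,0)})^k$. This has degree $N$, so $J$ maps to zero. Its top coefficient shows that the image contains $u^{(N,0)}$. Applying twists, the image contains every $u^{N\xi}$.

*It is surjective.* It remains to show that the subalgebra $\mathcal B\subset E$ spanned by braids is all of $E$.

Skeins are spanned by $V$-coloured webs with $N$-valent sinks and sources [Si]. Here sinks and sources are equal in number. A sink and a source can be brought together and replaced by a Hecke antisymmetrizer. So oriented tangles span $E$.

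Induct on the number $c$ of crossings in the projection of a tangle to $T^2$. By (8), crossings can be changed up to nonzero scalars, modulo $\mathcal B$. Change them so that the arcs form a braid and the closed components lie in separate layers above it. This settles diagrams without closed components. It also reduces the problem to a single knot $k$ with at most $c$ crossings, together with the identity braid.

Moving $k$ across a marked point produces, by (8), an error term with at most $c$ crossings and no closed component. So this move multiplies $k$ by $v^{\pm2}$ modulo $\mathcal B$.

Suppose $k$ has homology class $\xi\ne0$. Translate it once around the torus in an integral direction $\eta$ with $\omega(\xi,\eta)\ne0$. Modulo $\mathcal B$, this multiplies $k$ by $v^{\pm2n\omega(\xi,\eta)}$ times a root of unity. Hence $k\in\mathcal B$.

If $\xi=0$, the projected curve is null-homotopic. By [dGS], it can be made simple by Reidemeister moves that never increase the number of crossings. It can then be shrunk to a small unknot. Again $k\in\mathcal B$.

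Thus $\overline H$ surjects onto $\widehat E$, and Theorem 7 gives injectivity. ∎

Suppose $E_n^\zeta\ne0$. Since $V^{\otimes n}$ is a summand of $V^{\otimes(n+kN)}$, the algebra $E_n^\zeta$ is a corner of $E^\zeta_{n+kN}$, cut out by an idempotent of degree zero. This idempotent is full, because $\widehat E^\zeta_{n+kN}$ is simple. Every irreducible representation of degree $n$ occurs in some $V^{\otimes(n+kN)}$. Therefore
$$V^{\otimes n}\text{ generates the degree-}n\text{ objects of }\mathcal C^\zeta\text{ under sums and summands.}\tag{9}$$

**Proposition 12.** Suppose $E_n^\zeta\ne0$, and either $\zeta=1$ or $N\mid n$. Let $r$ be the order of $\zeta$, and write $\gcd(n,N)=rg$ and $N=rgd$. Then
$$E_n^\zeta\sim Q_{g,d}(v^{r^2})\rtimes S_g,\qquad\deg m_x=r|x|\bmod N.$$

*Proof.* Run the Euclidean algorithm on $(n,N)$ using Proposition 10(a,b). It ends in case (c), so $\widehat E\sim A_{g,r}\rtimes S_g$.

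Throughout this chain, multiply the product of elements of degrees $\xi,\eta$ by $v^{-\omega(\xi,\eta)}$. This preserves markings and full idempotents of degree zero. On the skein side, the $u^{N\xi}$ become central, and setting them equal to $1$ gives $E$.

On the other side, the product becomes $m_xm_y=v^{r^2\omega_g(x,y)}m_{x+y}$. The radical of $\omega_g$ is $\iota(\mathbb Z^2)$, so the centre of the crossed product is spanned by the $m_{\iota(\xi)}$. Comparing degrees, $u^{N\xi}$ corresponds to $c(\xi)m_{\iota(d\xi)}$ for a character $c$ of $\mathbb Z^2$. This character is invariant under $\tau_\pm$, hence trivial. Taking the corresponding central quotients proves the claim. ∎

## 5. Twisted traces and the $\mathrm{SL}_N$ theorems

Let $L$ be a finitely generated abelian group with an integral alternating form $\langle\,,\rangle$ that is nondegenerate on $L_{\mathbb Q}$. Let $\rho:L\to\Theta$ be a homomorphism to a finite abelian group. Let $Q$ be the quantum torus with product $m_xm_y=v^{\langle x,y\rangle}m_{x+y}$, graded by $\rho$.

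The algebra $Q\rtimes\Theta^\vee$ has basis $m_x1_o$. Here the $1_o$, $o\in\Theta$, are orthogonal idempotents with $m_x1_o=1_{o+\rho x}m_x$. Let $\theta$ be an automorphism of all these data, and put
$$\mathcal H_\theta=\{(x,o):\rho x=(\theta-1)o\}\big/\{((\theta-1)y,\rho y):y\in L\}.$$
For $\Theta=0$ this is $L/(\theta-1)L$. The next lemma extends the computation in [Ki, GJV].

**Lemma 13.** $HH_0(Q\rtimes\Theta^\vee,\theta)$ has a basis indexed by $\operatorname{Tors}\mathcal H_\theta$. Automorphisms of the data that commute with $\theta$ permute this basis in the natural way.

*Proof.* It suffices to impose $ab=\theta(b)a$ for $b=1_o$ and $b=m_y$. The first relations kill $m_x1_o$ unless $\rho x=(\theta-1)o$. The second say
$$m_x1_o\equiv v^{\langle y+\theta y,x\rangle+\langle y,\theta y\rangle}m_{x'}1_{o+\rho y},\qquad x'=x+(\theta-1)y.$$

The class of $(x,o)$ is torsion exactly when $x\in(\theta-1)L_{\mathbb Q}$. If it is not torsion, there is $y$ with $\theta y=y$, $\rho y=0$ and $\langle y,x\rangle\ne0$. So $m_x1_o\equiv0$.

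If $x=(\theta-1)a$ in $L_{\mathbb Q}$, put $f(x)=\langle a,x\rangle$. This is independent of the choice of $a$, and the exponent above equals $f(x')-f(x)$. Fix compatible rational powers of $v$. The relations then just identify the elements $v^{f(x)}m_x1_o$ within each torsion class. Automorphisms commuting with $\theta$ preserve $f$. ∎

We also use the standard decomposition
$$HH_0(B\rtimes S_g,\gamma)=\bigoplus_{[w]}HH_0(B,w\gamma)_{C(w)},\tag{10}$$
for $\gamma$ commuting with $S_g$, and the gluing formula
$$\mathrm{Sk}_G(M_\gamma)=HH_0(\mathrm{SkCat}_G(T^2),\gamma).\tag{11}$$
See [Ki, §§2.2, 3.1] for both.

**Lemma 14.** For all sufficiently large $n$, we have $E^1_n\ne0$. For all sufficiently large multiples $n$ of $N$, we have $E_n^\zeta\ne0$ for every $\zeta$.

*Proof.* It suffices to find a nonzero object of the given degree. The empty object of $\mathcal C^1$ is nonzero, as one sees by embedding $T^2\times[0,1]$ in $S^3$. So the degree-zero objects of $\mathcal C^1$ are described by $B=Q_{N,1}(v)\rtimes S_N$.

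Let $w$ be an $N$-cycle. Then $w-1$ is invertible on $L_{N,1}\otimes\mathbb Q$. By Lemma 13 and (10), $HH_0(B,1)$ is nonzero in every degree $\xi\in(\mathbb Z/N)^2$. So $T^3$ contains a nonzero skein of homology class $(\xi,0)$. Cutting along another coordinate torus gives a nonzero object of any prescribed degree.

For the twisted case, consider skeins in $T^3$ that avoid a coordinate circle $\ell$, with the $\zeta$-relation for passing through $\ell$. Cut along a coordinate torus parallel to $\ell$. In the resulting $T^2\times[0,1]$, join $\ell$ to one boundary component by an annulus. We may erase $\ell$ if we weight each skein by $\zeta$ to the power of its intersection number with this annulus. This identifies the twisted skein module with $HH_0(\mathcal C^1,\kappa)$, for a grading automorphism $\kappa$.

The map $w-1$ is surjective on $\operatorname{Hom}(L_{N,1},K^\times)$. So $w\kappa$ is conjugate to $w$ by an automorphism that rescales the $m_x$. Hence $[1]\ne0$ in $HH_0(Q_{N,1},w\kappa)$. This class is $C(w)$-invariant, so it survives in (10).

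There is thus a nonzero twisted skein of homology class zero. Cutting it along a torus transverse to $\ell$ gives a nonzero degree-zero object of $\mathcal C^\zeta$. ∎

**Proof of Theorem 3.** The first assertion follows from (9), Proposition 12 and Lemma 14.

The elements $m_{\iota(\xi)}$ span a central copy of $K[(\mathbb Z/d)^2]$ in $Q_{g,d}(v)\rtimes S_g$. Grading automorphisms permute the resulting $d^2$ blocks transitively, and one block is $Q_{g,1}(v)\rtimes S_g$.

For $g=1$ this block is $K$. For $g\geq2$, by the first assertion, it describes the degree-zero objects for $\mathrm{SL}_g$ at parameter $v^g$. The nonzero empty object generates these, by the argument for (9). Exactly $\phi(d)$ residues $n$ have $\gcd(n,N)=N/d$, which gives (1). ∎

**Proof of Theorem 1 for $\mathrm{SL}_N$.** Represent $\gamma$ by a word in the two twists. By (11) and Theorem 3, the skein module is the direct sum over $gd=N$ of $\phi(d)$ copies of $HH_0(Q_{g,d}(v)\rtimes S_g,\gamma)$. By (10) and Lemma 13 with $\Theta=0$, this space has dimension $o_{g,d}(\gamma)$. ∎

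## 6. The group $\mathrm{PGL}_N$

**Lemma 15.** For objects $W,W'$ of the $\mathrm{PGL}_N$ skein category of $T^2$, the natural map
$$\operatorname{Hom}(W,W')\to\prod_{\zeta^N=1}\operatorname{Hom}_{\mathcal C^\zeta}(W,W')_0$$
is an isomorphism. The subscript denotes homology class zero.

*Proof.* Cut the handlebody $(T^2\setminus\{*\})\times[0,1]$ along two discs. Its relative skein modules become direct sums of spaces of invariant tensors, indexed by the two irreducible representations crossing the discs. Their degrees record the homology class. So when all boundary colours have degree zero, the $\mathrm{PGL}_N$ module is the class-zero part of the $\mathrm{SL}_N$ module.

Apply this also with a small ball around a point of the line $*\times[0,1]$ removed. It follows that $\operatorname{Hom}(W,W')$ is the class-zero $\mathrm{SL}_N$ module of the handlebody, modulo passing degree-zero strands through the line.

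Let $\mathsf M$ be the operator that adds a small $V^*$-coloured meridian of the line and divides by $\dim_qV$. Given a strand of degree $j\geq0$, create $j$ small $V^*$-coloured unknots beside it. Pass the strand and one side of each unknot through the line together; their total degree is zero. This shows that passing the strand and then applying $\mathsf M^j$ is the identity.

In particular $\mathsf M^N=1$. The eigenspaces of $\mathsf M$ are precisely the factors on the right. ∎

**Proof of Theorem 1 for $\mathrm{PGL}_N$.** Take a large multiple $n$ of $N$. Braids provide units of every degree in $E_n^\zeta$. This has two consequences.

First, the idempotents used for (9) remain full in the degree-zero subalgebras. So by Lemma 15, the $\mathrm{PGL}_N$ skein category is equivariantly Morita equivalent to $\prod_\zeta(E_n^\zeta)_0$.

Second, with $\Theta=(\mathbb Z/N)^2$, the idempotent $1_0$ is full in $E_n^\zeta\rtimes\Theta^\vee$. Its corner is $(E_n^\zeta)_0$.

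Let $\zeta$ have order $r$, and put $g=N/r$. Apply Proposition 12, (10) and Lemma 13, with $L=L_{g,1}$ and $\rho x=r|x|$. The contribution of $\zeta$ to (11) is the sum over $[w]$ of the number of $C(w)$-orbits on $\operatorname{Tors}\mathcal H_\theta$, where $\theta=w\gamma$.

The group $\mathcal H_\theta$ is the middle cohomology of a complex $L\to L\oplus\Theta\to\Theta$. Replace $L\to\Theta$ by its lift $(\mathbb Z^2)^g\to\mathbb Z^2$. This does not change the cohomology, because the kernel complex $\iota(\mathbb Z^2)\to N\mathbb Z^2$ is acyclic. Since $\mathbb Z^2$ is torsion-free, $\operatorname{Tors}\mathcal H_\theta$ is the torsion in the cokernel of
$$(\mathbb Z^2)^g\to(\mathbb Z^2)^g\oplus\mathbb Z^2,\qquad y\mapsto((\theta-1)y,\ r|y|).$$

With respect to the unimodular invariant forms $\sum_i\omega(x_i,y_i)$ and $\omega$, the transpose of this map is
$$(x,\xi)\mapsto(\theta^{-1}-1)x+\iota(r\xi).$$
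Its cokernel is $L_{g,r}/(1-\theta)L_{g,r}$.

The torsion subgroups of the cokernels of a lattice map and of its transpose are naturally Pontryagin dual. A finite group has equally many orbits on a finite abelian group and on its dual, by Fourier transform. So $\zeta$ contributes $o_{g,r}(\gamma)$. There are $\phi(r)$ roots of unity of order $r$, which proves the formula. ∎

## 7. Proof of Corollary 2

We follow Kaya's count [Ka], which is the case $d=1$. Put $F_k=\mathbb Z^2/(1-\gamma^k)\mathbb Z^2$ and $a_k=|F_k|=|\operatorname{tr}\gamma^k-2|$. Diagonalizing $\gamma$ gives
$$\sum_{j\geq0}b_jz^j:=\exp\sum_{k\geq1}a_k\frac{z^k}k=1+\frac{a_1z}{1-|\operatorname{tr}\gamma|z+z^2}.$$
So $b_j=a_1U_j$ for $j\ge1$.

All cokernels in the definition of $o_{g,d}(\gamma)$ are finite. An endomorphism of a finite abelian group has kernel and cokernel of equal order. So Burnside's lemma gives, with $L=L_{g,d}$,
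$$o_{g,d}(\gamma)=\frac1{g!}\sum_{wc=cw}\big|L/((1-w\gamma)L+(1-c)L)\big|.$$

Let $c$ have cycle type $\nu$. The element $w$ permutes the cycles of $c$. Before we divide by $\iota(d\mathbb Z^2)$, an orbit consisting of $k$ cycles of length $l$ contributes a summand $F_k$.

In that summand, $\iota(d\xi)$ maps to $dl(1+\gamma+\dots+\gamma^{k-1})\xi$. This vanishes exactly when $dl\xi=0$ in $F_1$. The term indexed by $(w,c)$ is therefore
$$\frac{|F_1/d\gcd(\nu)F_1|}{a_1}\prod_{\text{orbits}}a_k.$$

For fixed $c$, the element $w$ induces independent uniformly distributed permutations of the cycles of each length. By the cycle index formula, the average of $\prod a_k$ is $\prod_ib_{j_i}$, where the $j_i$ are the multiplicities in $\nu$. Thus
$$o_{g,d}(\gamma)=\frac1{a_1}\sum_{\nu\vdash g}|F_1/d\gcd(\nu)F_1|\prod_ib_{j_i}.$$

Insert this in Theorem 1, and let $\mu\vdash N$ be obtained by multiplying the parts of $\nu$ by $d$. For $m=\gcd\mu$, we have $\sum_{d\mid m}\phi(d)=m$. Also $m\,|F_1/mF_1|=|H_1(M_\gamma;\mathbb Z/m)|$, since $H_1(M_\gamma)=\mathbb Z\oplus F_1$. The corollary follows. ∎
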